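\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[main]{Lemma}
\newtheorem*{them}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CP{{\mathbb C \mathbb P}}
\def\Y{\mathscr{Y}}
\DeclareMathOperator{\kod}{Kod}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Blowing Up \& the Yamabe Invariant\\ in Kodaira Dimension $-\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Albanese and LeBrun \cite{AL} showed that blowing up preserves the Yamabe invariant of every compact complex surface of Kodaira dimension $\neq-\infty$, and asked what happens for rational and ruled surfaces. We prove that blowing up a point changes the Yamabe invariant of {\sf every} minimal rational or ruled surface. Outside class {\sf VII}, their theorem thus becomes an equivalence. We also find the exact Yamabe invariant of the one-point blow-up of any minimal irrational ruled surface, and we answer a question of LeBrun by showing that $\Y(S^2\times S^2)>\Y(\CP_2)$. The main analytic step is to determine the Yamabe constant of $S^2\times\RR^2$.
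\end{abstract}

If $g$ is a Riemannian metric of scalar curvature $s$ on a smooth compact $4$-manifold $M$, the {\em Yamabe constant} of its conformal class is
$$Y(M,[g])=\inf_{u\not\equiv0}\frac{\int_M(6|\nabla u|^2+su^2)\,d\mu}{\left(\int_Mu^4\,d\mu\right)^{1/2}},$$
and the {\em Yamabe invariant} of $M$ is $\Y(M)=\sup_gY(M,[g])$. Aubin \cite{aubin} proved that $\Y(M)\leq\Y(S^4)=8\sqrt6\pi$, and LeBrun \cite{lcp2} proved that $\Y(\CP_2)=12\sqrt2\pi$.

For compact complex surfaces, this invariant is closely tied to the Kodaira dimension. The following result is due to LeBrun \cite{lky} when $b_1$ is even, and was completed by Albanese and LeBrun \cite[Theorems A and B]{AL}.

\begin{them}[Albanese--LeBrun]
Let $M$ be a compact complex surface with $\kod(M)\neq-\infty$, and let $X$ be its minimal model. Then $\Y(M)=\Y(X)$. This number is zero if $\kod(M)\in\{0,1\}$, and negative if $\kod(M)=2$.
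\end{them}

The surfaces left out of this statement are those of class {\sf VII}, which have $b_1=1$, and the rational and ruled surfaces, which have $b_1$ even. In class {\sf VII}, the Kodaira dimension predicts neither the sign of $\Y$ nor its behavior under blowing up \cite{alba,GL}. Rational and ruled surfaces all have $\Y>0$, but its exact value was known only for $\CP_2$, and it is posed as an open problem in \cite[\S5]{AL} whether a blow-up can ever alter it. Our first result shows that, for minimal surfaces, it always does.

\begin{main}\label{change}
Let $X$ be a minimal compact complex surface that is not of class {\sf VII}, and let $M\approx X\#\overline{\CP}_2$ be its blow-up at one point. Then
$$\Y(M)=\Y(X)\quad\Longleftrightarrow\quad\kod(X)\neq-\infty.$$
More precisely, $\Y(M)>\Y(X)$ if $X=\CP_2$, while $\Y(M)<\Y(X)$ for every other such $X$ with $\kod(X)=-\infty$.
\end{main}

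In particular, the invariant is not even monotone under blowing up:
$$\Y(\CP_2)<\Y(\CP_2\#\overline{\CP}_2)>\Y(\CP_2\#2\overline{\CP}_2).$$
For irrational surfaces, we can say exactly how far the invariant falls.

\begin{main}\label{exact}
Let $M$ be the one-point blow-up of a minimal ruled surface over a curve $\Sigma$ of genus $\geq1$, so that $M\approx(S^2\times\Sigma)\#\overline{\CP}_2$. Then
$$\Y(M)=12\sqrt2\pi.$$
\end{main}

The same number gives the optimal quantitative form of the relation between the Kodaira dimension and the sign of $\Y$.

\begin{main}\label{gap}
Let $M$ be a compact complex surface that is not of class {\sf VII}. Then
\begin{eqnarray*}
\Y(M)\geq12\sqrt2\pi&\Longleftrightarrow&\kod(M)=-\infty,\\
\Y(M)=0&\Longleftrightarrow&\kod(M)=0\mbox{ or }1,\\
\Y(M)<0&\Longleftrightarrow&\kod(M)=2.
\end{eqnarray*}
Moreover, $\Y(M)\geq18\pi$ if $M$ is a $\CP_1$-bundle over a curve.
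\end{main}

LeBrun \cite[Main Question]{lrat} asked whether $\Y(M)\geq\Y(\CP_2)$ for every rational surface, the open case being $S^2\times S^2$. Theorem \ref{gap} answers this affirmatively, and covers the irrational ruled surfaces as well. B\"ohm, Wang, and Ziller \cite{bwz} had shown that $\Y(S^2\times S^2)>16\pi$. Akutagawa, Florit, and Petean \cite{AFP} had bounded $\Y(S^2\times\Sigma)$ from below by the Yamabe constant of $S^2\times\RR^2$, and asked whether this constant can be computed using only functions on $\RR^2$. Isoperimetric methods give lower bounds for it \cite{PR,RV}, but, to our knowledge, none that reaches $\Y(\CP_2)$. We will show that the question of \cite{AFP} has a positive answer for $S^2\times\RR^2$. Our upper bounds build on the spin$^c$ estimate of Gursky and LeBrun \cite{GL}, who applied it to manifolds with definite intersection form.

In \S\ref{reduction}, we reduce the three theorems to a lower bound and an upper bound. The upper bound is proved in \S\ref{dirac}, using Dirac operators on finite covers. The lower bound occupies \S\S\ref{ground}--\ref{obata}, and rests on a modification of Obata's argument for a metric that is not Einstein. Finally, \S\ref{outlook} describes what remains open. Throughout, $\Delta=\dv\nabla$, and $\tau$ denotes the signature.

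\section{Reduction to Two Lemmas}\label{reduction}

Let $Z=S^2\times\RR^2$, with the product $g$ of the unit round metric and the Euclidean metric. Its scalar curvature is $2$, and its Yamabe constant is
$$Y_\infty=\inf_{0\neq u\in H^1(Z)}\frac{\mathcal E(u)}{\|u\|_{L^4}^2},\qquad\mathcal E(u)=\int_Z(6|\nabla u|^2+2u^2)\,d\mu .$$
The Sobolev inequality shows that $Y_\infty>0$. After normalization, the Euler--Lagrange equation is
\begin{equation}\label{EL}
\Delta u=\tfrac13u-u^3 .
\end{equation}
Let $Q$ be the ground state of this equation on $\RR^2$, that is, its positive, radial, decaying solution. We recall its properties in \S\ref{ground}.

\begin{lem}\label{lower}
The infimum $Y_\infty$ is achieved by the pull-back of $Q$ to $Z$, and
$$Y_\infty=6\Big(4\pi\int_{\RR^2}Q^4\,dx\Big)^{1/2}\geq18\pi .$$
\end{lem}

\begin{lem}\label{upper}
Let $X$ be a holomorphic $\CP_1$-bundle over a compact curve $\Sigma$, and let $M$ be obtained from $X$ by blowing up $k$ times, where $k\in\{1,2,3\}$. Then
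$$\Y(M)\leq\begin{cases}4\pi\sqrt{2k+16}&\mbox{if $\Sigma$ has genus $\geq1$,}\\[2pt]
2\pi\sqrt{8k+66}&\mbox{if $\Sigma$ has genus $0$.}\end{cases}$$
In particular, $\Y(M)<\Y(S^4)$.
\end{lem}

The link between $Z$ and ruled surfaces is the following fact. For product bundles it is contained in \cite[Theorem 1.1]{AFP}, and we use the same localization argument.

\begin{prop}\label{bundle}
Every holomorphic $\CP_1$-bundle $X$ over a compact curve $\Sigma$ satisfies $\Y(X)\geq Y_\infty$.
\end{prop}

\begin{proof}
Reduce the smooth structure group to $\mathbf{SO}(3)$, and choose a connection, along with a metric $h$ on $\Sigma$. Let $g_t$ be the resulting submersion metric over $(\Sigma,t^2h)$, whose fibers are totally geodesic unit spheres. By O'Neill's formulas \cite[Chapter 9]{besse}, its scalar curvature is $s_t=2+O(t^{-2})$ as $t\to\infty$.

Given a small $\epsilon>0$, cover $\Sigma$ by finitely many coordinate disks $U_i$ on which $h$ is within a factor $1+\epsilon$ of the Euclidean metric, and trivialize the bundle near each $\overline U_i$. When the coordinates are dilated by $t$, the connection coefficients become $O(t^{-1})$. For large $t$, the part of $X$ over $U_i$ is therefore identified with an open subset of $Z$ in such a way that $g_t$ is within a factor $1+2\epsilon$ of $g$.

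Choose $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$, and note that $|\nabla\chi_i|_{g_t}=O(t^{-1})$. For large $t$ and any $u\in C^\infty(X)$, we then have
\begin{align*}
\int_X(6|\nabla u|^2+s_tu^2)&=\sum_i\int_X\Big[6|\nabla(\chi_iu)|^2+\Big(s_t-6\sum_j|\nabla\chi_j|^2\Big)(\chi_iu)^2\Big]\\
&\geq(1-C\epsilon)Y_\infty\sum_i\|\chi_i^2u^2\|_{L^2}\ \geq\ (1-C\epsilon)Y_\infty\|u^2\|_{L^2},
\end{align*}
where all norms refer to $g_t$, and $C$ is an absolute constant. Now let $\epsilon\to0$.
\end{proof}

\begin{prop}\label{implies}
Lemmas \ref{lower} and \ref{upper} imply Theorems \ref{change}, \ref{exact}, and \ref{gap}.
\end{prop}

\begin{proof}
By the Albanese--LeBrun theorem, we need only consider surfaces with $\kod=-\infty$ that are not of class {\sf VII}. By the Enriques--Kodaira classification \cite{bpv}, such a surface is either $\CP_2$, or is obtained from a $\CP_1$-bundle $X$ over a curve by blowing up $k\geq0$ times. Lemma \ref{lower} and Proposition \ref{bundle} give
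\begin{equation}\label{eighteen}
\Y(X)\geq18\pi>12\sqrt2\pi=\Y(\CP_2).
\end{equation}
Kobayashi \cite[Theorem 2]{okob} proved that $\Y(M_1\#M_2)\geq\min\{\Y(M_1),\Y(M_2)\}$ whenever both invariants on the right are non-negative. Hence
$$\Y(X\#k\overline{\CP}_2)\geq12\sqrt2\pi$$
for all $k$, which proves Theorem \ref{gap}. If $k=1$ and the base has positive genus, Lemma \ref{upper} gives the opposite inequality, which proves Theorem \ref{exact}.

For a base of any genus, Lemma \ref{upper} and \eqref{eighteen} give
$$\Y(X\#\overline{\CP}_2)\leq2\pi\sqrt{74}<18\pi\leq\Y(X).$$
This proves Theorem \ref{change} for all the minimal surfaces in question except $\CP_2$. But the one-point blow-up of $\CP_2$ is a $\CP_1$-bundle over $\CP_1$, so the last case follows from \eqref{eighteen}.
\end{proof}

\section{Upper Bounds via Dirac Operators}\label{dirac}

Let $M$ be a compact connected oriented $4$-manifold. A metric splits each $c\in H^2(M,\RR)$ as $c^++c^-$, according to the self-dual and anti-self-dual parts of its harmonic representative. We call $c$ {\sf virtually characteristic} if its pull-back to some finite cover $\widehat M\to M$ is the real image of an integral lift of $w_2(\widehat M)$.

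For the trivial cover, the next estimate is that of Gursky and LeBrun \cite{GL}. Applying their result directly to an $n$-fold cover would cost a factor of $\sqrt n$. We avoid this loss by choosing the conformal factor on $M$, and passing to the cover only for the index theorem.

\begin{prop}\label{virtual}
Let $c\in H^2(M,\RR)$ be virtually characteristic, and let $g$ be any metric on $M$. Then
\begin{eqnarray*}
c^2>\tau(M)&\Longrightarrow&Y(M,[g])\leq4\pi\sqrt{2(c^+)^2},\\
c^2<\tau(M)&\Longrightarrow&Y(M,[g])\leq4\pi\sqrt{2|(c^-)^2|}.
\end{eqnarray*}
\end{prop}

\begin{proof}
Reversing the orientation interchanges the two claims, so assume that $c^2>\tau(M)$. Let $\alpha$ be the harmonic representative of $c$, so that $\|\alpha^+\|^2_{L^2}=(c^+)^2$. If the claim fails, there is a smooth function $f>4\sqrt2\pi|\alpha^+|$ with $\|f\|_{L^2}<Y(M,[g])$. For every $u\not\equiv0$, we then have
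$$\int_M\big[6|\nabla u|^2+(s-f)u^2\big]d\mu\geq\big(Y(M,[g])-\|f\|_{L^2}\big)\|u\|_{L^4}^2>0 .$$
Thus the lowest eigenvalue of $-6\Delta+s-f$ is positive. If $u>0$ is a corresponding eigenfunction, the scalar curvature of $g'=u^2g$ satisfies
\begin{equation}\label{pointwise}
s'=u^{-3}(-6\Delta+s)u>u^{-2}f>4\sqrt2\pi|\alpha^+|_{g'} .
\end{equation}

Now pull $g'$ and $\alpha$ back to a cover $\widehat M$, of degree $n$, on which $c$ is the first Chern class of a spin$^c$ structure. The pointwise inequality \eqref{pointwise} persists. Give the determinant line bundle a connection of curvature $-2\pi i\alpha$. The associated Dirac operator has index $n(c^2-\tau(M))/8>0$, so it annihilates some positive spinor $\Phi\not\equiv0$. Clifford multiplication by $\alpha^+$ has eigenvalues $\pm i\sqrt2|\alpha^+|$ on positive spinors, so the Lichnerowicz formula gives
$$0\geq\int_{\widehat M}\Big[|\nabla\Phi|^2+\tfrac14\big(s'-4\sqrt2\pi|\alpha^+|_{g'}\big)|\Phi|^2\Big]d\mu_{g'} .$$
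This contradicts \eqref{pointwise}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
The cohomology of $M$ is torsion-free, $b_+(M)=1$, and $\tau(M)=-k$. Call a basis $B,F,E_1,\ldots,E_k$ of $H^2(M,\ZZ)$ {\em standard} if $B\cdot F=1$, $E_i^2=-1$, and all other products of basis elements vanish. There is a standard basis in which $F$ is pulled back from the generator of $H^2(\Sigma,\ZZ)$. This is clear if $X$ has even intersection form. Otherwise, $X$ carries a class $S$ with $S^2=S\cdot F=1$; if $E_1'$ is the first exceptional class, we then take $B=S-E_1'$ and $E_1=F-E_1'$. In any standard basis, Wu's formula shows that an integral class lifts $w_2$ exactly when the coefficients of $B$ and $F$ are even and those of the $E_i$ are odd.

Fix a metric $g$, and let $\omega$ be the class of a self-dual harmonic form, normalized so that $\omega^2=1$. For every $c$, we then have
$$(c^+)^2=(c\cdot\omega)^2,\qquad|(c^-)^2|=(c\cdot\omega)^2-c^2 .$$
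Since $\omega^\perp$ is negative definite, $\omega\cdot F\neq0$. Given a standard basis, set
$$c_t=tF+3E_1+E_2+\cdots+E_k .$$
Then $c_t^2=-k-8<\tau(M)$ for every $t$. Whenever $c_t$ is virtually characteristic, Proposition \ref{virtual} therefore gives
\begin{equation}\label{ct}
Y(M,[g])\leq4\pi\sqrt{2\big[k+8+(c_t\cdot\omega)^2\big]} .
\end{equation}

\medskip\noindent{\sf Positive genus.} Take $F$ to be pulled back from $\Sigma$. For each $n$, the curve $\Sigma$ has an unbranched $n$-fold cover, and $F$ becomes divisible by $n$ on the induced cover of $M$. Hence $c_{2m/n}$ is virtually characteristic for every integer $m$. Thus \eqref{ct} holds for all rational $t$, and so, by continuity, for all real $t$. Choosing $t$ so that $c_t\cdot\omega=0$, we obtain $Y(M,[g])\leq4\pi\sqrt{2k+16}$.

\medskip\noindent{\sf Genus zero.} There are now no covers to use, so we instead adapt the basis to $\omega$. Among the standard bases with $x:=\omega\cdot F>0$, choose one for which $x$ is least. This is possible because the positive-definite quadratic form $2(\omega\cdot v)^2-v^2$ takes the value $2x^2$ at the lattice point $F$. Put $y=\omega\cdot B$ and $b_i=\omega\cdot E_i$, so that
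\begin{equation}\label{unit}
1=\omega^2=2xy-\sum b_i^2 .
\end{equation}
The substitutions $E_i\mapsto-E_i$ and $(B,E_i)\mapsto(B+2E_i+2F,\,E_i+2F)$ take standard bases to standard bases and fix $F$. Using these, their inverses, and permutations of the $E_i$, we arrange that
$$x\geq b_1\geq b_2\geq b_3\geq0,$$
where $b_i:=0$ for $i>k$.

A null class $F'$ with $F'\cdot F>0$ lies in the same half of the light cone as $F$, and so has $\omega\cdot F'>0$. Interchanging $B$ and $F$, the minimality of $x$ thus gives $y\geq x$. If $k\geq2$, reflection in the class $B-E_1-E_2$, which has square $-2$, is a lattice isometry sending $F$ to $F+B-E_1-E_2$. Minimality therefore also gives $y\geq b_1+b_2$, an inequality which is automatic when $k=1$.

We claim that $x\leq1$. Indeed, \eqref{unit} gives $1\geq2xy-b_1^2-2b_2^2$. If $b_1+b_2\leq x$, then $b_1^2+2b_2^2\leq(b_1+b_2)^2\leq x^2$, and so $1\geq x^2$. If instead $b_1+b_2>x$, then $0\leq x-b_1\leq\min(b_2,x-b_2)$, and so
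$$1\geq2x(b_1+b_2)-b_1^2-2b_2^2=x^2+2b_2(x-b_2)-(x-b_1)^2\geq x^2 .$$

If $x\leq\frac12$, choose an even integer $t$ with $|c_t\cdot\omega|\leq x$. Then \eqref{ct} gives $Y(M,[g])\leq2\pi\sqrt{8k+66}$. If $\frac12\leq x\leq1$, we instead use the characteristic class $c=2B+2F-\sum E_i$, for which $c^2=8-k>\tau(M)$. By \eqref{unit},
$$0<c\cdot\omega=2x+2y-\sum b_i=2x+\frac1x-\sum\frac{b_i(x-b_i)}x\leq2x+\frac1x\leq3 .$$
Proposition \ref{virtual} then gives the stronger bound $Y(M,[g])\leq12\sqrt2\pi$. Since $g$ was arbitrary, the lemma follows.
\end{proof}

\section{Estimates for the Planar Ground State}\label{ground}

Let $r$ denote the distance from the origin in $\RR^2$. It is classical \cite{BL,weinstein} that \eqref{EL} has a smooth positive radial solution $Q(r)$ on $\RR^2$ such that $Q'<0$ for $r>0$, and such that $Q$ and $Q'$ decay exponentially. We fix such a solution, and set
$$\sigma=-Q'/Q,\qquad\rho=\sigma/r .$$
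Since $Q$ is a decaying solution of an exponentially small perturbation of the Bessel equation $f''+f'/r=f/3$, we have $\sigma\to1/\sqrt3$ as $r\to\infty$.

The numerical part of Lemma \ref{lower} comes from the sharp Hausdorff--Young inequality. This way of estimating Gagliardo--Nirenberg constants goes back to Nasibov \cite{nasibov}.

\begin{lemma}\label{mass}
$\int_{\RR^2}Q^4\,dx\geq9\pi/4$.
\end{lemma}

\begin{proof}
Use the Fourier transform with kernel $\exp(-2\pi ix\cdot\xi)$. The Babenko--Beckner inequality \cite{beckner} on $\RR^2$ states that $\|f\|_{L^4}^4\leq\frac{16}{27}\|\hat f\|_{L^{4/3}}^4$. Put $w(\xi)=\frac13+4\pi^2|\xi|^2$, so that $\int w^{-2}d\xi=\frac3{4\pi}$. By \eqref{EL},
$$\int w|\hat Q|^2d\xi=\int\big(|\nabla Q|^2+\tfrac13Q^2\big)dx=\int Q^4dx .$$
H\"older's inequality therefore gives
$$\int Q^4dx\leq\frac{16}{27}\Big(\int w^{-2}d\xi\Big)\Big(\int w|\hat Q|^2d\xi\Big)^2=\frac4{9\pi}\Big(\int Q^4dx\Big)^2 ,$$
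and the claim follows.
\end{proof}

We next introduce two functions that will turn out to describe the trace-free Ricci tensor of the metric $Q^2g$ on $Z$:
\begin{equation}\label{defs}
\delta=2(\sigma'+\sigma^2-\rho),\qquad\lambda=\rho-\tfrac12+\tfrac34\delta .
\end{equation}
The functions $\rho$, $\delta$, and $\lambda$ are smooth and even in $r$, and $\delta(0)=0$. Equation \eqref{EL} says that $\sigma'=\sigma^2-\rho-\frac13+Q^2$, so
\begin{equation}\label{explicit}
\lambda=3\sigma^2-2\rho-1+\tfrac32Q^2 .
\end{equation}
In particular, $\lambda\to0$ as $r\to\infty$. Moreover,
\begin{equation}\label{system}
\delta=\tfrac23(1+2\lambda-2\rho),\qquad r\rho'=\tfrac12\delta-r^2\rho^2,\qquad r\lambda'=2r^2\rho\lambda-\delta .
\end{equation}
The first two identities restate \eqref{defs}. For the third, differentiate \eqref{explicit}:
$$\lambda'=6\sigma\sigma'-2\rho'-3\sigma Q^2=\sigma(6\sigma^2-4\rho-2+3Q^2)-\frac\delta r=2\sigma\lambda-\frac\delta r .$$

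\begin{lemma}\label{pinch}
For all $r>0$, we have $0<\lambda\leq\frac16$.
\end{lemma}

\begin{proof}
Consider $P=r^{4/3}Q^2\lambda$, a Pohozaev-type function of the kind used in uniqueness proofs for ground states; cf.\ \cite{SW}. It tends to $0$ at both ends of $(0,\infty)$, and \eqref{system} gives
$$P'=\tfrac23r^{1/3}Q^2(2\rho-1).$$
If $\lambda\leq0$ somewhere in $(0,\infty)$, then $P$ attains a non-positive minimum at some $r_0>0$. At that point, $\lambda\leq0$, $\rho=\frac12$, and $\rho'\geq0$. But then \eqref{system} gives $r_0\rho'=\frac23\lambda-\frac14r_0^2<0$, a contradiction. Hence $\lambda>0$.

For the upper bound, rewrite \eqref{system} as
$$r\lambda'=(2r^2\lambda+\tfrac43)\rho-\tfrac23(1+2\lambda),\qquad\rho'=r\rho(\lambda-\rho)-\tfrac12\lambda' .$$
Together, these imply that
$$(2r^2\lambda+\tfrac43)\rho'=r\rho\,(2r^2\lambda^2-\tfrac23)-(r^2\rho+r^2\lambda+\tfrac23)\lambda' .$$
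Differentiating the formula for $r\lambda'$, and substituting, we obtain
\begin{equation}\label{second}
\lambda''+\Big(\frac3r+r(\lambda-\rho)\Big)\lambda'=\rho\Big(4\lambda+2r^2\lambda^2-\frac23\Big).
\end{equation}
Now $\lambda$ attains a positive maximum at some $r_1\geq0$. The left-hand side of \eqref{second} is non-positive there; if $r_1=0$, it equals $4\lambda''(0)$. Also $\rho(r_1)>0$, because $Q'<0$ for $r>0$, while $\rho(0)=\lambda(0)+\frac12$. Hence $4\lambda(r_1)\leq\frac23$.
\end{proof}

These bounds allow us to construct the weight needed in \S\ref{obata}.

\begin{lemma}\label{weight}
There is a smooth bounded odd function $\beta(r)$ such that, for all $r>0$,
\begin{equation}\label{beta}
\frac32\beta^2+\frac{2\beta}r=\lambda
\end{equation}
and
\begin{equation}\label{Gamma}
\Gamma:=\beta'+\frac\beta r-\sigma\beta-\frac{\beta^2}8+\frac\delta2-\lambda>0 .
\end{equation}
\end{lemma}

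\begin{proof}
Let $\beta=r\lambda\big/\big(1+\sqrt{1+3r^2\lambda/2}\big)$ be the positive root of \eqref{beta}. It is smooth and odd, and $0<\beta\leq\frac13$ for $r>0$, by Lemma \ref{pinch}. Differentiating \eqref{beta}, and using \eqref{system}, we find that
$$(2+3r\beta)\beta'=\frac{2\beta}r+2r\sigma\lambda-\delta=\frac{2\beta}r+4\sigma\beta+3r\sigma\beta^2-\delta .$$
By \eqref{beta}, we also have $\Gamma=\beta'-\sigma\beta+\frac12\delta-\frac\beta r-\frac{13}8\beta^2$. Hence
\begin{align*}
(2+3r\beta)\Gamma&=2\sigma\beta+\tfrac32r\beta\delta-\tfrac{25}4\beta^2-\tfrac{39}8r\beta^3\\
&=r\beta\Big(2\rho+\frac32\delta-\frac{13}4\lambda+\frac\beta{4r}\Big)
=r\beta\Big(1-\frac54\lambda+\frac\beta{4r}\Big),
\end{align*}
where the last step uses $2\rho+\frac32\delta=1+2\lambda$. This is positive, since $\lambda\leq\frac16$.
\end{proof}

\section{Lower Bounds via Obata's Method}\label{obata}

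A function on $Z=S^2\times\RR^2$ will be called {\sf axial} if it is invariant under rotations of $\RR^2$. Thus an axial function depends on $r$ and on a point of $S^2$. We write $\nabla_S$ and $\Delta_S$ for the gradient and Laplacian of the $S^2$ factor. We will show that $Y_\infty$ is achieved by an axial function, and then that $Q$ is the only possible candidate.

\begin{lemma}\label{exists}
The infimum $Y_\infty$ is achieved by a smooth positive axial solution $u\in H^1(Z)$ of \eqref{EL}.
\end{lemma}

\begin{proof}
First, $Y_\infty<8\sqrt6\pi$, as was shown in \cite{AFP}. Indeed, the function $e^{-r^2/6}$ has Yamabe quotient exactly $8\sqrt6\pi$, but no non-zero multiple of it solves \eqref{EL}.

Take a minimizing sequence $u_j\geq0$ with $\|u_j\|_{L^4}=1$. Symmetric decreasing rearrangement on each slice $\{p\}\times\RR^2$ preserves all $L^q$ norms. It does not increase the Dirichlet energy in the $\RR^2$ directions, by the P\'olya--Szeg\H{o} inequality. Nor does it increase the energy in the $S^2$ directions, because it is an $L^2$ contraction that commutes with rotations of $S^2$. We may therefore assume that the $u_j$ are axial. Passing to a subsequence, we may also assume that $u_j\to u$ weakly in $H^1$, strongly in $L^2_{\rm loc}$, and almost everywhere.

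Suppose that $u=0$. Applying the $3$-dimensional Sobolev inequality on the cylinders $S^2\times[n,n+1]$, and recalling that $d\mu$ contains a factor of $r$, we obtain
$$\int_{r\geq R}u_j^4\,d\mu\leq\frac CR\,\|u_j\|_{H^1}^4$$
for every integer $R\geq1$. Moreover, the embedding $H^1\subset L^4$ is compact on the $3$-manifold $S^2\times[1,R]$. Hence $\int_{r\geq1}u_j^4\,d\mu\to0$. Let $0\leq\chi\leq1$ be a cut-off function that equals $1$ for $r\leq1$ and $0$ for $r\geq2$. We may regard $\chi u_j$ as a function on the product of $S^2$ with a large flat torus. For each $\epsilon>0$, Aubin's Sobolev inequality \cite{aubin} then gives
$$(8\sqrt6\pi-\epsilon)\|\chi u_j\|_{L^4}^2\leq6\|\nabla(\chi u_j)\|^2_{L^2}+C_\epsilon\|\chi u_j\|_{L^2}^2\leq\mathcal E(u_j)+o(1).$$
Since $\|\chi u_j\|_{L^4}\to1$, this contradicts $Y_\infty<8\sqrt6\pi$.

Thus $a:=\|u\|_{L^4}^4\in(0,1]$. The Brezis--Lieb lemma \cite{brezislieb} gives $\|u_j-u\|_{L^4}^4\to1-a$, so
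$$Y_\infty=\mathcal E(u)+\lim\mathcal E(u_j-u)\geq Y_\infty\big(\sqrt a+\sqrt{1-a}\big).$$
Hence $a=1$, and $u$ is a minimizer. A positive multiple of $u$ solves \eqref{EL} weakly. It is smooth by Trudinger's regularity theorem \cite{trud}, and positive by the strong maximum principle.
\end{proof}

The next lemma will dispose of the boundary terms at infinity.

\begin{lemma}\label{decay}
Let $u\in H^1(Z)$ be a smooth positive axial solution of \eqref{EL}, and set $\phi=Q/u$. Then $\phi$, $\phi^{-1}$, and $\nabla^2\phi$ are bounded, and $|\nabla\phi|=O(e^{-2r/5})$.
\end{lemma}

\begin{proof}
The $H^1$ norm of $u$ on the $3$-dimensional cylinder $S^2\times[n,n+3]$ tends to zero as $n\to\infty$, and hence so does the $L^2$ norm of $u^3$. Interior $H^2$ estimates therefore show that $u\to0$ uniformly as $r\to\infty$. For large $r$, we thus have $\frac14u\leq\Delta u\leq\frac13u$, while
$$\Delta e^{-r/2}\leq\tfrac14e^{-r/2},\qquad\Delta e^{-3r/5}\geq\tfrac13e^{-3r/5}.$$
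The maximum principle now gives
\begin{equation}\label{crude}
C^{-1}e^{-3r/5}\leq u\leq Ce^{-r/2},
\end{equation}
and interior estimates give $|\nabla u|=O(e^{-r/2})$. The same bounds hold for $Q$.

Write $u=\bar u(r)+v$, where a bar denotes the average over $S^2$, and put $N(r)=\int_{S^2}v^2$. The first positive eigenvalue of $-\Delta_S$ is $2$, so, for large $r$,
$$\tfrac12\Delta N\geq\int_{S^2}\Big[|\nabla_Sv|^2+\tfrac13v^2-v(u^3-\bar u^3)\Big]\geq\Big(\tfrac73-3\max_{S^2}u^2\Big)N\geq2N .$$
Comparison with $e^{-2r}$ gives $N=O(e^{-2r})$. Since $(\Delta-\frac13)v=O(e^{-3r/2})$, interior estimates then give $|v|+|\nabla v|=O(e^{-r})$. As $\sigma$ is bounded, both $v/Q$ and its gradient are $O(e^{-2r/5})$.

Next, the Wronskian $rQ^2(\bar u/Q)'=r(Q\bar u'-Q'\bar u)$ tends to zero at infinity, and its derivative is $rQ\big(Q^2\bar u-\overline{u^3}\big)=O(re^{-2r})$. Hence $(\bar u/Q)'=O(e^{-4r/5})$.

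It follows that $\psi=u/Q$ satisfies $|\psi-\ell|+|\nabla\psi|=O(e^{-2r/5})$ for some constant $\ell\geq0$. If $\ell$ were zero, we would have $u=O(e^{-9r/10})$, contradicting \eqref{crude}. So $\psi$ is bounded above and below by positive constants. Finally, Schauder estimates for the equation $\Delta\psi-2\sigma\psi_r=Q^2(\psi-\psi^3)$ show that $\nabla^2\psi$ is bounded. The claims for $\phi=1/\psi$ follow.
\end{proof}

Obata's argument \cite{obata} compares a metric of constant scalar curvature with a conformally related Einstein metric. Related integral identities give symmetry results on manifolds of positive Ricci curvature \cite{BVV} and on cylinders \cite{DEL}. Our reference metric $Q^2g$ is not Einstein, and its trace-free Ricci tensor contributes an indefinite term. We will absorb this term by adding a second divergence, built from the function $\beta$ of Lemma \ref{weight}.

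\begin{prop}\label{unique}
The only smooth positive axial solution $u\in H^1(Z)$ of \eqref{EL} is $u=Q$.
\end{prop}

\begin{proof}
Set $\phi=Q/u$. The metrics $\tilde g=Q^2g$ and $u^2g=\phi^{-2}\tilde g$ both have scalar curvature $6$. Let $T$ be the trace-free Ricci tensor of $\tilde g$, and let $H$ be the trace-free $\tilde g$-Hessian of $\phi$, both regarded as covariant $2$-tensors.

\medskip\noindent{\sf Step 1: Obata's identity.} Working for the moment with respect to $\tilde g$, the transformation law for the scalar curvature reads
\begin{equation}\label{phi}
\phi\Delta\phi=2|\nabla\phi|^2+1-\phi^2 .
\end{equation}
Differentiating gives $\phi\,d\Delta\phi=4H(\nabla\phi,\cdot)-2\phi\,d\phi$. Since $\mathrm{Ric}=T+\frac32\tilde g$, the Ricci identity then yields
$$\dv H=\tfrac34\,d\Delta\phi+\mathrm{Ric}(\nabla\phi,\cdot)=3\phi^{-1}H(\nabla\phi,\cdot)+T(\nabla\phi,\cdot).$$
The vector field $V$ dual to $\phi^{-3}H(\nabla\phi,\cdot)$ therefore satisfies
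\begin{equation}\label{V}
\dv V=\phi^{-3}\big[\,|H|^2+T(\nabla\phi,\nabla\phi)\big].
\end{equation}
If we keep the tensors $H$ and $T$, but now use $g$ to take gradients, duals, norms, and divergences, then $V$ and both sides of \eqref{V} are all multiplied by $Q^4$. So \eqref{V} also holds with respect to the product metric $g$, which we use from now on.

\medskip\noindent{\sf Step 2: Separating the directions.} Where $r>0$, let $\partial_r$ and $\theta$ be the radial and angular unit vectors of $\RR^2$. Since $d\log Q=-\sigma\,dr$, the conformal transformation laws show that $T$ and $H$ are, respectively, the trace-free parts of
$$\mathrm{Ric}_g-2\nabla^2\log Q+2\sigma^2dr\otimes dr\qquad\mbox{and}\qquad\nabla^2\phi+\sigma(dr\otimes d\phi+d\phi\otimes dr).$$
The first of these tensors is diagonal, with eigenvalue $\delta+2\rho$ on $\partial_r$, eigenvalue $2\rho$ on $\theta$, and eigenvalue $1$ on $TS^2$. Setting $\eta=\nabla_S\phi$, and using \eqref{defs}, we get
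\begin{equation}\label{T}
T(\nabla\phi,\nabla\phi)=\lambda\phi_r^2+\big(\tfrac12\delta-\lambda\big)|\eta|^2 .
\end{equation}
Next, put
$$m=\nabla_S\phi_r+\sigma\eta,\qquad D=\Delta_S\phi-\frac2r\phi_r .$$
Then $m$ is dual to the restriction of $H(\partial_r,\cdot)$ to $TS^2$. Let $a=H(\theta,\theta)$, and let $b$ be the trace of $H$ on $TS^2$. Because $\phi$ is axial, $\nabla^2\phi(\theta,\theta)=\phi_r/r$, and so $D=b-2a$. The Cauchy--Schwarz inequality gives $D^2\leq6(a^2+\frac12b^2)$. Hence
\begin{equation}\label{H}
|H|^2\geq2|m|^2+a^2+\tfrac12b^2\geq2|m|^2+\tfrac16D^2 .
\end{equation}

\medskip\noindent{\sf Step 3: The correction term.} Consider the vector field
$$W=\beta\phi^{-3}\big(|\eta|^2\partial_r-\phi_r\,\eta\big),$$
which is smooth on all of $Z$ because $\beta$ is smooth and odd. Since $W$ is orthogonal to $\nabla\phi$, the derivative of $\phi^{-3}$ does not contribute to its divergence. Thus
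\begin{align*}
\phi^3\dv W&=\Big(\beta'+\frac\beta r\Big)|\eta|^2+\beta\langle\eta,\nabla_S\phi_r\rangle-\beta\phi_r\Delta_S\phi\\
&=\Big(\beta'+\frac\beta r-\sigma\beta\Big)|\eta|^2+\beta\langle\eta,m\rangle-\beta\phi_rD-\frac{2\beta}r\phi_r^2 .
\end{align*}
Combining this with \eqref{V}, \eqref{T}, and \eqref{H}, and completing squares, we obtain
$$\phi^3\dv(V+W)\geq2\Big|m+\frac\beta4\eta\Big|^2+\frac16(D-3\beta\phi_r)^2+\Big(\lambda-\frac{2\beta}r-\frac32\beta^2\Big)\phi_r^2+\Gamma|\eta|^2 .$$
The third term vanishes by \eqref{beta}. Therefore
$$\dv(V+W)\geq\phi^{-3}\,\Gamma\,|\eta|^2\qquad\mbox{for }r>0.$$

By Lemma \ref{decay}, $V$ and $W$ decay exponentially, so their fluxes through the hypersurface $r=R$ tend to zero as $R\to\infty$. Since $\Gamma>0$ by \eqref{Gamma}, the divergence theorem forces $\eta\equiv0$. Equations \eqref{V} and \eqref{T} now give $\dv V\geq\phi^{-3}\lambda\phi_r^2$. As $\lambda>0$, a second application of the divergence theorem shows that $\phi_r\equiv0$. Hence $\phi$ is constant, and \eqref{phi} shows that $\phi\equiv1$.
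\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
By Lemma \ref{exists} and Proposition \ref{unique}, $Q$ achieves $Y_\infty$. Equation \eqref{EL} gives $\mathcal E(Q)=6\int_ZQ^4d\mu$, so Lemma \ref{mass} yields
$$Y_\infty=6\Big(4\pi\int_{\RR^2}Q^4dx\Big)^{1/2}\geq6\sqrt{9\pi^2}=18\pi ,$$
as claimed.
\end{proof}

In view of Proposition \ref{implies}, this completes the proofs of Theorems \ref{change}, \ref{exact}, and \ref{gap}.

\section{Remaining Questions}\label{outlook}

We have not determined the Yamabe invariant of any $\CP_1$-bundle over a curve. The Yamabe quotient of $Q$ was evaluated numerically in \cite{AFP}, and Lemma \ref{lower} turns that computation into the statement $Y_\infty\approx59.405$. This may be compared with $\Y(S^4)\approx61.562$. (Our proofs use only the bound $Y_\infty\geq18\pi$, and involve no numerical work.) It seems natural to ask whether $\Y(S^2\times T^2)=Y_\infty$. We have also left open the technical question of \cite{lrat}, which asks whether one particular product metric on $S^2\times S^2$ is a Yamabe minimizer.

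For non-minimal rational surfaces, our results give
$$16.97\,\pi<\Y(\CP_2)\leq\Y(\CP_2\#2\overline{\CP}_2)\leq2\pi\sqrt{74}<17.21\,\pi .$$
Together with Theorem \ref{exact}, this suggests that every rational or ruled surface of non-zero signature might have Yamabe invariant $12\sqrt2\pi$. A proof would need a new idea, since \eqref{ct} is no better than Aubin's bound once $k\geq4$.

Finally, class {\sf VII} cannot be admitted in Theorem \ref{change} or Theorem \ref{gap}. Indeed, the Inoue--Bombieri surfaces have $\kod=-\infty$, but Albanese \cite{alba} showed that they and all their blow-ups have $\Y=0$. As is explained in \cite[\S5]{AL}, the global spherical shell conjecture would imply that $\Y\geq0$ throughout class {\sf VII}. A proof of that conjecture has recently been announced \cite{gss}; nothing in the present paper depends on it.

\end{document}
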